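\documentclass[a4paper]{article}

\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
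\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm m}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\Qbar}{{\overline\bQ}}
\newcommand{\hh}{{\hat h}}
\newcommand{\ab}{{\mathrm{ab}}}
\newcommand{\tor}{{\mathrm{tor}}}

\title{An Ax--Schanuel inequality for heights\\ on semiabelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove an inequality of Ax--Schanuel type for semiabelian varieties in which points of bounded height play the role of constants. It extends the bounded height theorem of Habegger and K\"uhne to degenerate subvarieties: a point of large height at which a subvariety meets an algebraic subgroup of complementary dimension lies on an anomalous subvariety of bounded degree and bounded height. We also extend the specialization theorem of Amoroso, Masser and Zannier from tori to all semiabelian varieties, and we show that the isolated points of $X\cap[n]^{-1}Y$ in an abelian variety or a torus have height bounded independently of $n$. The results hold over $\Qbar$, and more generally over proper adelic curves of characteristic zero that satisfy a Siegel lemma.
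\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a subvariety of a semiabelian variety $G$ over $\Qbar$, and let $G^{[\dim X]}$ be the union of the algebraic subgroups of codimension at least $\dim X$. An irreducible subvariety $Y\subset X$ is \emph{anomalous} if it lies in a coset of an algebraic subgroup $N$ with
\[ \dim Y>\max\{0,\ \dim X+\dim N-\dim G\}.\]
The Bounded Height Conjecture of Bombieri, Masser and Zannier \cite{BMZ07} says that the height is bounded on the points of $X\cap G^{[\dim X]}$ that lie on no anomalous subvariety. Habegger proved it for tori and abelian varieties \cite{Hab09a,Hab09b}, K\"uhne proved it in general \cite{Kuh20}, and Ge has a version for abelian schemes \cite{Ge24}. The theorem gives no information when $X$ is \emph{degenerate}, that is, covered by anomalous subvarieties. The height can then be unbounded on every open subset \cite{Via09}.

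Amoroso, Masser and Zannier found that part of the conclusion survives in one degenerate situation. If $\cC$ is a curve and $V$ a subvariety of a torus, the points $x\in\cC$ with $[n]x\in V$ and $[n]\cC\not\subset V$ for some $n$ have bounded height \cite[Corollary~1.3]{AMZ17}, although $\cC\times V$ is degenerate \cite[\S2.2]{AMZ17}. They obtain this together with a specialization theorem for finitely generated groups of sections over a curve \cite[Theorem~1.2]{AMZ17}. Their proof uses Wronskians of monomials. They ask for abelian analogues, both for constant abelian varieties and for non-isotrivial families \cite[\S2.3]{AMZ17}.

The Zilber--Pink conjecture concerns subgroups of codimension greater than $\dim X$, and asserts nothing in complementary dimension. It was recently proved for abelian varieties \cite{Ope26}, and proofs for mixed Shimura varieties have been announced; see \cite[\S1]{DO26}. Here we treat complementary dimension with no hypothesis on $X$, and we answer the question of Amoroso, Masser and Zannier for all constant semiabelian varieties. Our starting point is the Vojta--R\'emond inequality \cite{Rem05} for products of distinct varieties, in the form due to Dill \cite{Dil20}, and its extension to adelic curves by Jiang \cite{Jia26}.

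Let $S$ be a proper adelic curve \cite{CM20} whose field $K$ has characteristic zero, with the usual absolute values at the archimedean places. We write $(\Omega,\nu)$ for the measure space of $S\otimes_K\Kbar$. For $b\in\Kbar^\times$ the function $v\mapsto\log\abs b_v$ is integrable with integral zero, and the archimedean places have finite measure. For a tuple $z$ put $\abs z_v=\max_l\abs{z_l}_v$. The height of a projective point is $h(z)=\int_\Omega\log\abs z_v\,d\nu$, that of $b\in\Kbar$ is $h(1:b)$, and that of a polynomial is the height of its vector of coefficients. We assume the following throughout.

\begin{hypothesis}[Siegel estimate]\label{hyp:siegel}
There is a constant $\sigma_S$, and for each finite extension $F/K$ a constant $c_F$, with the following property. A homogeneous linear system over $F$ in $n\geqslant2$ unknowns, of rank at most $4n/5$ and with rows of height at most $\eta$, has a nonzero solution of height at most $\sigma_S\eta+c_F\log n$.
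\end{hypothesis}

This is a special case of \cite[Hypothesis~1.1]{Jia26}. For number fields it is the classical Siegel lemma, so all our results are unconditional over $\Qbar$. For geometric and arithmetic function fields see \cite[\S1 and Appendix~A]{Jia26}.

Every semiabelian variety over $\Kbar$ carries a canonical height $\hh$, recalled in Section~\ref{sec:reduction}. It is the N\'eron--Tate height on an abelian variety, and is comparable to the Weil height on a torus. Fix a semiabelian variety $G$ and a locally closed embedding of $G$ in a projective space. A closed subset of $G$ has \emph{type} $(D,\eta)$ if it is cut out in $G$ by forms of degree at most $D$ and height at most $\eta$. We write $\dim_x$ for local dimension at $x$.

\begin{theorem}\label{thm:main}
For every $D\geqslant1$ there are a finite set $\Sigma$ of connected algebraic subgroups of $G$ and a constant $C$ with the following property. Let $X\subset G$ be closed of type $(D,\eta)$, let $H\subset G$ be an algebraic subgroup, let $z\in G(\Kbar)$, and let $x\in X(\Kbar)\cap(H+z)$. Then there is $N\in\Sigma$ such that
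\[ \hh(x\bmod N)\leqslant C\bigl(1+\eta+\hh(z)\bigr),\]
and such that either $N=0$ or
\begin{equation}\label{eq:main}
 \dim_x\bigl(X\cap(x+N)\bigr)>\max\{0,\ \dim N-\dim H\}.
\end{equation}
\end{theorem}

The theorem is the uniform version of an inequality in an ultrapower of $\Kbar$ (Theorem~\ref{thm:ax}). There the elements of bounded height form an algebraically closed field $k$. If a point $x$ of $H$ is not $k$-rational, and $N$ is the smallest connected subgroup modulo which it becomes so, then
\[ \trdeg_kk(x)+\dim H\geqslant\dim N+1.\]
For the field of constants of a differential field in place of $k$, this is a consequence of Ax's theorem \cite{Ax72,Kir09}.

Taking $z=0$ and $\dim H\leqslant\dim G-\dim X$ gives the following.

\begin{corollary}\label{cor:bhc}
Let $X\subset G$ be an irreducible subvariety. There are a finite set $\Sigma$ of proper connected subgroups and a constant $C$ such that every $x\in X(\Kbar)\cap G^{[\dim X]}$ with $\hh(x)>C$ lies on an anomalous component of $X\cap(x+N)$, for some $N\in\Sigma$ with $\hh(x\bmod N)\leqslant C$.
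\end{corollary}

Outside the anomalous locus this is the theorem of Habegger and K\"uhne. On the anomalous locus, it says that only anomalous subvarieties of bounded degree and height can carry intersection points of large height. Theorem~\ref{thm:main} also contains the height bound in the Mordell--Lang theorem (Remark~\ref{rem:ml}).

Next let $\cC$ be an irreducible curve over $\Kbar$, with the height given by a projective embedding. Following \cite{AMZ17}, call a group $\Gamma$ of morphisms $\cC\to G$ \emph{constant-free} if, for every connected algebraic subgroup $N$, each element of $\Gamma$ that is constant modulo $N$ is torsion modulo $N$.

\begin{theorem}\label{thm:special}
Let $\Gamma$ be a finitely generated constant-free group of morphisms $\cC\to G$, and let $V\subset\cC\times G$ be closed. Then the height is bounded on the set of $t\in\cC(\Kbar)$ such that $(t,\gamma(t))\in V$ for some $\gamma\in\Gamma$ whose graph is not contained in $V$.
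\end{theorem}

For tori over $\Qbar$ this is \cite[Theorem~1.2]{AMZ17}, where it is also shown that some condition on $\Gamma$ is needed. For multiples of a point, the curve can be replaced by a variety of any dimension.

\begin{theorem}\label{thm:multiples}
Let $G$ be an abelian variety and $\omega=2$, or a torus and $\omega=1$. For every $D\geqslant1$ there is a constant $C$ with the following property. If $X,Y\subset G$ are closed of types $(D,\eta)$ and $(D,\eta')$, and $n\neq0$ is an integer, then every isolated point $x$ of $X\cap[n]^{-1}Y$ satisfies
\[ \hh(x)\leqslant C\bigl(1+\eta+\eta'/\abs n^\omega\bigr).\]
More generally, the points satisfying this bound are Zariski dense in every irreducible component of $X\cap[n]^{-1}Y$.
\end{theorem}

No exceptional locus has to be removed. The case of a curve $X$ in a torus is the result of \cite{AMZ17} quoted above. The case $X=Y$ of a curve in a torus was treated by Bays and Habegger \cite{BH15}, and for two curves in an abelian variety see also \cite{BDK26}.

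\begin{remark}\label{rem:limits}
One cannot replace $\dim H$ by $\dim(H\cap N)$ in \eqref{eq:main}, as the points $(2^n,2)$ of $\Gm\times\{2\}$ show. Theorem~\ref{thm:multiples} fails for mixed groups. Indeed, let $E$ be an elliptic curve over $\Qbar$ with Weierstrass coordinate $\wp$, let $P\in E(\Qbar)$ be non-torsion, and take for $X$ and $Y$ the curve $\{P\}\times\Gm$ and the graph of $\wp$. The solutions of $u^n=\wp(nP)$ have height of order $n$.

Unlike those of \cite{AMZ17}, our constants are not made effective. We also prove nothing about non-isotrivial families, so that part of the question in \cite[\S2.3]{AMZ17} is not settled here.
\end{remark}

The proof separates a sequence of points into parts whose heights grow at different rates, and then applies Vojta's method to the product of their loci. The closest earlier work is \cite[\S\S2--3]{Ope26}. For abelian varieties over $\Qbar$, that paper contains the decomposition into scales, the passage to a limiting real homomorphism, and Lemma~\ref{lem:ax} below. In the notation of our Theorem~\ref{thm:tower}, its sequence theorem excludes $\rk\Phi>d$; it also allows a bounded scale, which we do not need. All the results above require excluding $\rk\Phi=d$ as well. We do this for arbitrary semiabelian varieties and for loci that vary with the point. The approximation of real homomorphisms is an idea used in \cite{Hab09a,Hab09b}, and ultrapowers of fields with heights are used for other uniformity questions in \cite{Hul26}.

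The inequalities of \cite{Dil20,Jia26} assume a lower bound for intersection numbers on every subproduct through the point. We prove a variant for generic points which needs the bound on the whole product only, and whose constant is a ratio of two intersection numbers (Proposition~\ref{prop:vojta}). Section~\ref{sec:reduction} reduces the main inequality to a nondegenerate case. Sections~\ref{sec:relation} and~\ref{sec:index} prove the variant, following the steps of \cite[\S\S3--5]{Jia26} and using the product theorem proved there. Section~\ref{sec:finish} deduces the theorems.

\paragraph{AI disclosure}
This paper was written by a large language model. It has not been refereed or formally verified.

\section{Reduction to a nondegenerate tower}\label{sec:reduction}

The letter $c(v)$ denotes an integrable function on $\Omega$, which may change from line to line. We use the following consequence of the Nullstellensatz. If two finite families of sections generate the same line bundle on a projective variety over $\Kbar$, then the logarithms of their $v$-adic maximum norms differ by at most $c(v)$, uniformly in the point. In particular the height machine and Tate's limit argument are available over $S$.

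Let $G$ have torus $T$ and abelian quotient $\pi\colon G\to A$. Fix a symmetric very ample line bundle $L$ on $A$. Its N\'eron--Tate height $\norm\cdot^2$ is a positive semidefinite quadratic form on $A(\Kbar)\otimes\bR$. Fix a norm on $\Lambda=\Hom(\Gm,T)\otimes\bR$, and view characters of $T$ as linear forms on $\Lambda$. A homomorphism $\phi$ of semiabelian varieties induces maps $\phi^\ab$ of abelian quotients and $\phi^\tor$ of the spaces $\Lambda$.

For a character $\chi$, let $P_\chi\in\Pic^0(A)$ be the $\chi$-eigensheaf of $\pi_*\cO_G$. Choose $a\in A(\Kbar)$ and an isomorphism $L\otimes P_\chi\cong t_a^*L$. A nonzero section $\sigma$ of $L$ then gives a section $\sigma'=t_a^*\sigma$ of $L\otimes P_\chi$. The quotient
\begin{equation}\label{eq:u}
 u_\chi=\sigma'/\sigma
\end{equation}
is a rational function on $G$ which transforms under $T$ by $\chi$.

\begin{lemma}\label{lem:ell}
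There are homomorphisms $\ell\colon G(\Kbar)\to L^1(\Omega,\Lambda)$, satisfying $\ell\circ\phi=\phi^\tor\circ\ell$ for all homomorphisms $\phi$ of semiabelian varieties, such that
\[ \norm[\big]{\log\abs{u_\chi(x)}-\chi\ell(x)}_1\leqslant3\norm{\pi x}^2+O(1)\]
whenever $\sigma$ and $\sigma'$ do not vanish at $\pi x$. The implied constant depends on $u_\chi$ but not on $x$.
\end{lemma}

\begin{proof}
This is the usual construction of N\'eron functions; compare \cite{Voj96,Kuh20}. Complete $\sigma$ to a basis $(\sigma_l)$ of $H^0(A,L)$, and put
\[ \lambda_v(x)=\log\max_l\abs{\sigma_l'(x)}_v-\log\max_l\abs{\sigma_l(x)}_v.\]
The families $\sigma'_l(x+y)\sigma_{l'}(x)\sigma_{l''}(y)$ and $\sigma_l(x+y)\sigma'_{l'}(x)\sigma'_{l''}(y)$ generate the same line bundle on $A\times A$. Hence $\abs{\lambda_v(x+y)-\lambda_v(x)-\lambda_v(y)}\leqslant c(v)$, and $\ell_\chi(x)=\lim2^{-n}\lambda(2^nx)$ is a homomorphism within $c(v)$ of $\lambda$. A bounded homomorphism to $\bR$ is zero. So $\ell_\chi$ is independent of the choices, additive in $\chi$, and functorial. Define $\ell$ by $\chi\ell=\ell_\chi$. By the product formula, $\norm{\log\abs{u_\chi(x)}-\lambda(x)}_1$ is at most the sum of the heights of $(\sigma_l(x))_l$ and $(\sigma'_l(x))_l$. This sum is $\norm{\pi x}^2+\norm{\pi x+a}^2+O(1)$.
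\end{proof}

The canonical height is $\hh(x)=\norm{\pi x}^2+\norm{\ell(x)}_1$. It vanishes on torsion points and satisfies $\hh(x+y)\leqslant2\hh(x)+2\hh(y)$.

Fix a nonprincipal ultrafilter on $\bN$. From now on objects may depend on an index $i$, which we do not display. Assertions are meant for almost all $i$, and limits and the symbols $O$, $o$, $\asymp$ are taken along the ultrafilter. An object is \emph{fixed} if it does not depend on $i$. Let $\bK$ be the ultrapower of $\Kbar$. Finitely many varieties and maps over $\bK$ descend to a finitely generated ring, and so specialize to $\Kbar$ for almost all $i$. Specialization preserves irreducibility, inclusions, dimensions, finiteness of morphisms, degrees and intersection numbers.

For a sequence $\rho\geqslant1$, the elements of $\bK$ of height $O(\rho)$ form an algebraically closed field $\bK_{O(\rho)}\supset\Kbar$. If $\rho\to\infty$, so do the elements of height $o(\rho)$, and we call this field $\bK_{o(\rho)}$. Let $k$ be one of these fields. As $\chi$ runs through a basis of characters, $\pi$ and the $u_\chi$ give charts on $G$. So by Lemma~\ref{lem:ell}, a point $x\in G(\bK)$ is $k$-rational if and only if $\hh(x)$ is $O(\rho)$, respectively $o(\rho)$. There is a smallest fixed connected subgroup $N$ such that $x\bmod N$ is $k$-rational, because $G/(N\cap N')^0\to G/N\times G/N'$ is finite. We denote it by $N(x/k)$.

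A \emph{scale} is a sequence of powers of $4$ tending to infinity. A \emph{tower} is a family $(G_j,x_j,s_j)_{1\leqslant j\leqslant m}$, with $m\geqslant1$, of fixed nonzero semiabelian varieties $G_j$, points $x_j\in G_j(\bK)$ and scales $s_j$ such that
\[ s_{j+1}=o(s_j),\qquad\hh(x_j)=O(s_j),\qquad N(x_j/k_j)=G_j,\quad\text{where }k_j=\bK_{o(s_j)}.\]
Let $X_j\subset G_j$ be the Zariski closure of $x_j$ over $k_j$, and let $d_j\geqslant1$ be its dimension. In this section $G$, $A$, $\Lambda$, $X$ denote the products of the corresponding objects, and $d=\sum d_j$. The \emph{normalized point} consists of the two bounded sequences
\[ \bar x^\ab=\bigl(s_j^{-1/2}\pi x_j\bigr)_j\in A(\Kbar)\otimes\bR,\qquad\bar x^\tor=\bigl(s_j^{-1}\ell(x_j)\bigr)_j\in L^1(\Omega,\Lambda).\]

For abelian varieties $A$ and $B$, an element $\psi\in\Hom(A,B)_\bR$ acts on $A(\Kbar)\otimes\bR$ with operator norm $O(\abs\psi)$, where $\abs\cdot$ is a norm on $\Hom(A,B)_\bR$. After embedding a field of definition in $\bC$, it also acts faithfully on $\Lie A=H_1(A,\bR)$; its complex rank $\rk\psi$ does not depend on the embedding. The orthogonal projector of $\Lie B$ whose kernel is the image of $\psi$ belongs to $\End(B)_\bR$. Indeed it is a polynomial in $\psi\psi^*$, where $\psi^*$ is the adjoint for the polarizations.

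A \emph{real homomorphism} on $G$ is a fixed tuple $\Phi=(\psi,\chi_1,\dotsc,\chi_r)$ with $\psi\in\Hom(A,B)_\bR$ and $\chi_l\in\Lambda^\vee$. Its rank is $\rk\Phi=\rk\psi+\dim\sum_l\bR\chi_l$. It \emph{annihilates} the tower if
\[ \norm{\psi\bar x^\ab}+\sum_l\norm{\chi_l\bar x^\tor}_1=o(1).\]
All our results come from the following inequality.

\begin{theorem}\label{thm:tower}
If $\Phi$ annihilates a tower, then $\rk\Phi<d$.
\end{theorem}

To describe the nondegenerate case, choose a countable algebraically closed subfield of $\bK$ over which the $G_j$, the $X_j$, $B$ and their polarizations are defined, and embed it in $\bC$. For $\chi\in\Lambda^\vee$ there is a unique continuous homomorphism $\ell^\bC_\chi\colon G(\bC)\to\bR$ extending $\log\abs\chi$ on $T(\bC)$. Its differential is the real part of an invariant holomorphic form $\omega_\chi$. These forms split the sequence $0\to\Lie T\to\Lie G\to\Lie A\to0$, compatibly with homomorphisms. Let $W_\Phi\subset\Lie G$ be the common kernel of $\psi\circ\pi$ and the $\omega_{\chi_l}$. It has codimension $\rk\Phi$. We identify tangent spaces of $X$ with subspaces of $\Lie G$ by translation.

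\begin{proposition}\label{prop:nondeg}
If $W_\Phi\cap T_pX=0$ for some smooth point $p\in X(\bC)$, then $\Phi$ does not annihilate the tower.
\end{proposition}

This is proved in Section~\ref{sec:finish}. To reduce to it we use Ax's theorem in the following form \cite{Ax72}, \cite[Theorem~3.8]{Kir09}. Take a nonconstant holomorphic arc through a point $p$ of a complex semiabelian variety, everywhere tangent to a subspace $W$ of the Lie algebra. If $Z$ is its Zariski closure and $p+N$ is the smallest coset containing it, then
\begin{equation}\label{eq:ax}
 \dim Z+\dim(W\cap\Lie N)>\dim N.
\end{equation}
Let $W\subset\Lie G$ be a complex subspace. For a product $E=\prod E_j$ of connected algebraic subgroups $E_j\subset G_j$, write $X/E$ for the closure of the image of $X$ in $G/E$, and put
\[ \delta(E)=\dim X-\dim(X/E)-\dim E+\dim(W\cap\Lie E).\]
The next lemma and its proof follow \cite[\S3]{Ope26}, where the abelian case is treated.

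\begin{lemma}\label{lem:ax}
If $\delta(E)\leqslant0$ for all such $E$, then $W\cap T_pX=0$ for some smooth $p\in X(\bC)$.
\end{lemma}

\begin{proof}
Let $\lambda\in(\bC^\times)^m$ act on $\Lie G$ by $\lambda_j$ on the $j$-th factor. This action preserves every $T_pX$ and every $\Lie E$. Since $G$ has only countably many connected algebraic subgroups $N$, we can choose $\lambda$ so that $\dim(\lambda W\cap\Lie N)$ is minimal for all $N$ at once.

Suppose the conclusion fails. Near a very general $p$, the spaces $\lambda W\cap T_pX$ form a nonzero holomorphic subbundle of $TX$. Moreover $\dim(T_pX\cap\Lie E)=\dim X-\dim(X/E)$ for all $E$. Apply \eqref{eq:ax} to an integral curve through $p$ of a nonvanishing section of the subbundle. This gives $N$ with
\[ \dim(T_pX\cap\Lie N)+\dim(\lambda W\cap\Lie N)>\dim N.\]
Let $E_j$ be the projection to $G_j$ of the identity component of $N\cap\prod_{j'\geqslant j}G_{j'}$, and let $\mu=(\epsilon,\epsilon^2,\dotsc,\epsilon^m)$. Then $\mu\Lie N\to\Lie E$ as $\epsilon\to0$. Dimensions of intersections can only increase in the limit. Hence $\dim(T_pX\cap\Lie E)\geqslant\dim(T_pX\cap\Lie N)$ and, for small $\epsilon$,
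\[ \dim(W\cap\Lie E)=\dim(\lambda W\cap\Lie E)\geqslant\dim(\mu^{-1}\lambda W\cap\Lie N)\geqslant\dim(\lambda W\cap\Lie N).\]
As $\dim E=\dim N$, we get $\delta(E)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}, assuming Proposition~\ref{prop:nondeg}]
Take $W=W_\Phi$. Choose $E$ with $\delta(E)$ maximal, and take $E=0$ if the maximum is $\delta(0)=0$. Let $W'$ be the image of $W$ in $\Lie(G/E)$, and define $\delta'$ from $X/E$ and $W'$. For $E'\supset E$ we have $\delta(E')=\delta(E)+\delta'(E'/E)$, so $\delta'\leqslant0$. By Lemma~\ref{lem:ax}, $W'$ meets some tangent space of $X/E$ trivially.

Suppose $E\neq G$. The points $x_j\bmod E_j$ with $E_j\neq G_j$ form a tower, and the product of their loci is $X/E$. Let $\Pi\in\End(B)_\bR$ be the orthogonal projector whose kernel is the image under $\psi$ of the abelian quotient of $E$. Then $\Pi\psi$ factors through some $\psi'$ on the abelian quotient of $G/E$. Let $(\chi'_l)$ be a basis of the forms in $\sum\bR\chi_l$ that descend to $G/E$. Then $\Phi'=(\psi',(\chi'_l))$ annihilates the new tower, and $W_{\Phi'}=W'$. This contradicts Proposition~\ref{prop:nondeg}.

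Therefore $E=G$. Since $G\neq0$, our choice of $E$ gives $0<\delta(G)=d-\rk\Phi$.
\end{proof}

\section{Constructing a relation of small height}\label{sec:relation}

This section and the next involve only abelian varieties and split tori. Let $s_1,\dotsc,s_m$ be scales with $s_{j+1}=o(s_j)$, and put $k_j=\bK_{o(s_j)}$. Let $F_j\subset\bK_{O(s_j)}$ be a finitely generated extension of $k_j$ of transcendence degree $d_j\geqslant1$. Let $X_j$ be a $k_j$-variety with function field $F_j$, and $x_j\in X_j(\bK)$ its tautological generic point. Put $X=\prod X_j$ over $\bK$, $x=(x_j)$ and $d=\sum d_j$. We are given:
\begin{itemize}
\item points $\alpha_j\in A_j(F_j)$ of fixed abelian varieties, finite tuples $u_j$ in $F_j^\times$, and an element $w\in F_1\setminus k_1$;
\item a fixed homomorphism $\psi\colon\prod A_j\to B$, with a symmetric very ample line bundle $L_B$ on $B$, and fixed integer vectors $\chi_1,\dotsc,\chi_r$ indexed by the entries of $u=(u_j)$.
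\end{itemize}
View $\alpha=(\alpha_j)$, the monomials $u^{\chi_l}$ and $w$ as rational maps on $X$. On a projective model where they are morphisms, define globally generated classes
\[ \cM=(\psi\circ\alpha)^*L_B+\sum_l(u^{\chi_l})^*\cO(1),\qquad\cW=w^*\cO(1).\]
Finally put
\[ h_\cM=\norm[\big]{\psi\bigl((s_j^{-1/2}\alpha_j)_j\bigr)}^2+\frac12\sum_l\norm[\big]{\chi_l\bigl((s_j^{-1}\log\abs{u_j})_j\bigr)}_1.\]

\begin{proposition}[Vojta inequality for generic points]\label{prop:vojta}
If $\epsilon>0$ is fixed and $2d\epsilon(\cM^{d-1}\cdot\cW)<(\cM^d)$, then
\[ h_\cM\geqslant\epsilon\,h(w)/s_1-o(1).\]
\end{proposition}

Put $s=s_1^2$ and $a_j=s/s_j$. The $a_j$ are powers of $4$ tending to infinity, and $\abs a\coloneqq\sum a_j=o(s)$. For a polynomial $P$, let $\norm P_v$ be the sum of the absolute values of its coefficients if $v$ is archimedean, and their maximum otherwise. For a tuple take the maximum over its entries. Put $h^*(P)=\int\log\norm P_v\,d\nu\geqslant h(P)$. Functions $c(v)$ are fixed.

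Embed each $A_j$ projectively normally by a symmetric line bundle, and normalize one coordinate of $\alpha_j$ to be $1$. Choose a finite tuple $z_j$ of nonzero generators of $F_j$ over $k_j$. We require it to contain the nonzero coordinates of $\alpha_j$, the entries of $u_j$ and their inverses, and also $w$ if $j=1$. We may assume that $X_j=\Spec k_j[z_j]$. By Noether normalization, $k_j[z_j]$ is finite over a polynomial ring $k_j[\xi_j]$ in $d_j$ variables. Each entry $z$ of $z_j$ has a monic minimal polynomial $P_z\in k_j[\xi_j][Z]$.

Call a point of $X_j$ \emph{good} if no $z$ and no $\partial P_z/\partial Z$ vanishes there. The map $\xi_j$ is \'etale at good points. The point $x_j$ is good, and we choose another good point $y_j\in X_j(k_j)$. Put $y=(y_j)$ and $\xi=(\xi_j)$.

Let $p$ be $x$ or $y$. For each index $i$, a regular function on $X$ has a Taylor expansion $\sum g_\kappa(\xi-\xi(p))^\kappa$, where $\kappa=(\kappa_j)$. Given functions $R_j\geqslant1$ on $\Omega$, let $\norm g_{v,p}$ be the sum, or for nonarchimedean $v$ the supremum, of the numbers $\abs{g_\kappa}_v\prod_jR_j(v)^{-\abs{\kappa_j}}$. This norm is submultiplicative.

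\begin{lemma}\label{lem:radii}
One can choose the $R_j$ so that every coordinate $z$ satisfies $\norm z_{v,p}\leqslant\abs{z(p)}_v$ for nonarchimedean $v$ and $\norm z_{v,p}\leqslant2\abs{z(p)}_v$ for archimedean $v$, and so that $\int\log R_j\,d\nu$ is $O(s_j)$ if $p=x$ and $o(s_j)$ if $p=y$.
\end{lemma}

\begin{proof}
Let $z$ be an entry of $z_j$, and put $\zeta=z-z(p)$ and $\theta=\xi_j-\xi_j(p)$. Dividing the equation $P_z=0$ by $(\partial P_z/\partial Z)(p)$ gives $\zeta=f(\theta,\zeta)$, where $f$ is a polynomial in which neither $1$ nor $\zeta$ occurs as a monomial. Let $M(v)=\max\{1,\norm f_v,\abs{z(p)}_v^{-1}\}$. If $R_j\geqslant M^2$ and $\norm{\zeta'}_{v,p}\leqslant M^{-1}$, then each monomial of $f(\theta,\zeta')$ has norm at most $M^{-2}$, so $\norm{f(\theta,\zeta')}_{v,p}\leqslant M^{-1}$. The iterates starting from $0$ converge formally to $\zeta$, so $\norm\zeta_{v,p}\leqslant M^{-1}\leqslant\abs{z(p)}_v$. Take for $R_j$ the maximum of $M^2$ over the entries $z$. The coefficients of $f$ and $z(p)^{-1}$ lie in $F_j$ if $p=x$, and in $k_j$ if $p=y$. This gives the bounds for the integral.
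\end{proof}

Let $\cM_a$ be defined like $\cM$, with $(\alpha_j,u_j)$ replaced by $([\sqrt{a_j}]\alpha_j,u_j^{a_j})$. Let $\varphi\colon X\to\bP^N$ be the Segre product of the maps that define $\cM_a$ and of the maps $(1:z_j)$. It is an immersion, with hyperplane class $\cL=\cM_a+\sum_j\cZ_j$, where $\cZ_j$ comes from $X_j$. Since $h(1:b)=\frac12\norm{\log\abs b}_1$ for $b\neq0$, we have
\begin{equation}\label{eq:hphi}
 h(\varphi(x))=s\,h_\cM+O(s_1)=s\bigl(h_\cM+o(1)\bigr).
\end{equation}

\begin{lemma}\label{lem:charts}
There are finitely many tuples $\varphi^\mu$ of polynomials in the $z_j$, each representing $\varphi$ wherever it does not vanish. They have degree $O(a_j)$ in $z_j$ and satisfy $\log\norm{\varphi^\mu}_v\leqslant c(v)\abs a$. For each $v$ there is $\mu$ such that $\varphi^\mu(x)\neq0$ and
\begin{equation}\label{eq:chart}
 \log\norm{\varphi^\mu}_{v,x}\leqslant\log\abs{\varphi^\mu(x)}_v+c(v)\abs a.
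\end{equation}
\end{lemma}

\begin{proof}
Duplication on $A_j$ is given by quartic forms with no common zero on $A_j$. By iteration, $[\sqrt{a_j}]$ is given by a tuple $f_j$ of forms of degree $a_j$ with $\log\norm{f_j}_v\leqslant c(v)a_j$, such that $\log\abs{f_j(\zeta)}_v\geqslant a_j(\log\abs\zeta_v-c(v))$ on the cone over $A_j$.

Choose a fixed $n$ such that $\cO(n,\dotsc,n)\otimes\psi^*L_B^{-1}$ is generated by finitely many sections. Multiplying the coordinates of $\psi$ by these sections gives tuples $\psi^\mu$ of forms of multidegree $(n,\dotsc,n)$, which together have no common zero on $\prod A_j$. By Lemma~\ref{lem:radii}, every tuple $\psi^\mu((f_j(\alpha_j))_j)$ has $\norm\cdot_{v,x}$ at most $\exp(c(v)\abs a)\prod_j\abs{\alpha_j}_v^{na_j}$. By the Nullstellensatz, for each $v$ one of them has value at $x$ of size at least $\exp(-c(v)\abs a)\prod_j\abs{\alpha_j}_v^{na_j}$.

Let $\varphi^\mu$ be the Segre product of this tuple with the remaining factors of $\varphi$. Their entries are monomials of degree $O(a_j)$ in $z_j$, and for monomials an estimate of the form \eqref{eq:chart} follows directly from Lemma~\ref{lem:radii}.
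\end{proof}

Choose $\tilde\varphi$ among the $\varphi^\mu$ with $\tilde\varphi(x)\neq0$, and put $b=\lfloor\epsilon a_1\rfloor$. Let $e\geqslant1$ be an integer parameter. The expression $e\cdot o(s)$ will mean $e$ times a sequence that is $o(s)$ and does not depend on $e$. There is a fixed $C_1$ such that $Q(\tilde\varphi)$ and $w^{be}Q(\tilde\varphi)$ have degree at most $C_1ea_j$ in $z_j$ for every form $Q$ of degree $e$. Given weights $e_j$, the \emph{index} of a nonzero function $g$ at a good point is the minimum of $\sum_j\abs{\kappa_j}/e_j$ over its nonzero Taylor coefficients $g_\kappa$. Let $\Delta$ be the degree of $\xi$ on $X$, and $\Nm$ the corresponding norm.

\begin{lemma}\label{lem:norm}
There is a fixed integer $C_2$ such that the following holds with $e_j=C_2ea_j$. Let $g$ be a polynomial of degree at most $C_1ea_j$ in $z_j$ which is nonzero on $X$. Then $\Nm(g)$ is a nonzero polynomial of degree at most $e_j$ in $\xi_j$, and
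\[ h(\Nm(g))\leqslant\Delta h^*(g)+e\cdot o(s).\]
At a good point $p$, the index of $g$ is at most the index of $\Nm(g)$ at $\xi(p)$, and hence at most $m$.
\end{lemma}

\begin{proof}
Since $g$ is integral over the polynomial ring in $\xi$, its norm is a polynomial. The value of $\Nm(g)$ at a general point is the product of the values of $g$ at the $\Delta$ points above it. The equations $P_z=0$ show that $z_j$ grows at most like a fixed power of $\xi_j$, which gives the degree bound.

They also show that $\abs{z_j}_v\leqslant M_j(v)\coloneqq\max_z\norm{P_z}_v$ above the $v$-adic unit polydisc, and $\int\log M_j\,d\nu=o(s_j)$. The coefficients of a polynomial are bounded by its supremum on that polydisc, taken over an algebraically closed complete field. So those of $\Nm(g)$ are at most $(\norm g_v\prod_jM_j(v)^{C_1ea_j})^\Delta$. Integration gives the height bound.

Finally $\Nm(g)/g$ is a rational function on $X$ which is integral over the polynomial ring. It is therefore regular at the smooth point $p$.
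\end{proof}

\begin{proposition}\label{prop:relation}
There are a sequence of integers $e\geqslant1$ and forms $Q_0,Q_1$ of degree $e$ such that $h^*(Q_0,Q_1)=o(es)$ and, on $X$,
\begin{equation}\label{eq:relation}
 Q_1(\tilde\varphi)=w^{be}Q_0(\tilde\varphi)\neq0.
\end{equation}
\end{proposition}

\begin{proof}
Put $\Pi=\prod_ja_j^{d_j}$. Proposition~\ref{prop:homog} gives $(\cL^d)\geqslant(\cM_a^d)=\Pi\,(\cM^d)$. Intersecting with $\cW$ or $\cZ_j$ amounts to replacing a factor of $X$ by a general hypersurface section of it. So the same proposition, applied to each term of the expansion of $\cL^{d-1}$, gives
\[ (\cL^{d-1}\cdot\cW)=a_1^{-1}\Pi\,\bigl((\cM^{d-1}\cdot\cW)+o(1)\bigr).\]
Since $\cW^2=0$, the assumption on $\epsilon$ implies
\begin{equation}\label{eq:volumes}
 \bigl((\cL+b\cW)^d\bigr)=(\cL^d)+db\,(\cL^{d-1}\cdot\cW)\leqslant\tfrac32(\cL^d).
\end{equation}

Now hold $i$ constant and let $e\to\infty$. Take $Q_0$ and $Q_1$ in the span of a set of monomials that form a basis, in degree $e$, of the homogeneous coordinate ring of the closure of $\varphi(X)$. The number of unknown coefficients is $n\sim2(\cL^d)e^d/d!$. The linear map
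\[ (Q_0,Q_1)\longmapsto g=w^{be}Q_0(\tilde\varphi)-Q_1(\tilde\varphi)\]
factors through the space of sections of $e(\cL+b\cW)$. By \eqref{eq:volumes}, its rank is at most $4n/5$ for large $e$.

By Lemma~\ref{lem:norm}, $g$ vanishes on $X$ if and only if its Taylor coefficients $g_\kappa$ at $y$ vanish for $\sum\abs{\kappa_j}/e_j\leqslant m$. These are linear equations over a finite extension $F/K$ that does not depend on $e$. By Lemmas~\ref{lem:radii} and~\ref{lem:charts}, the logarithms of the $v$-adic sizes of their coefficients are at most
\[ c(v)e\abs a+O(e)\sum_ja_j\bigl(\log\abs{(1,z_j(y_j))}_v+\log R_j(v)\bigr).\]
As $y_j$ is $k_j$-rational, the rows have height at most $e\cdot o(s)$. Hypothesis~\ref{hyp:siegel} gives a nonzero solution with $h^*(Q_0,Q_1)\leqslant e\cdot o(s)+O(\log n)+c_F\log n$. For each $i$, choose $e$ so large that the last two terms add up to at most $e$. If $Q_0(\tilde\varphi)$ vanished on $X$, then so would $Q_1(\tilde\varphi)$, and both forms would be zero by the choice of monomials.
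\end{proof}

\section{The index tends to zero}\label{sec:index}

We use the arithmetic product theorem of Faltings \cite{Fal91} in the following form. It is a weakening of \cite[Theorem~4.2]{Jia26}, which adapts R\'emond's version for number fields \cite{Rem01}.

\begin{theorem}\label{thm:product}
Given $\tau>0$ and $d_1,\dotsc,d_m\geqslant1$, there is a constant $C_3$ with the following property. Let $e_1,\dotsc,e_m$ be positive integers with $e_{j+1}\geqslant C_3e_j$. Let $P$ be a nonzero polynomial over $\Kbar$, of degree at most $e_j$ in a block $\xi_j$ of $d_j$ variables. Suppose that its index at a point $(p_j)$, for the weights $e_j$, exceeds $\tau$. Then for some $j$ there is a nonzero polynomial $U$ in $\xi_j$ with
\[ U(p_j)=0,\qquad\deg U\leqslant C_3,\qquad e_jh(U)\leqslant C_3\bigl(h(P)+e_1+\dotsb+e_m\bigr).\]
\end{theorem}

Keep the forms of Proposition~\ref{prop:relation} and the weights $e_j=C_2ea_j$.

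\begin{proposition}\label{prop:index}
The index of $Q_0(\tilde\varphi)$ at $x$ is $o(1)$.
\end{proposition}

\begin{proof}
Suppose that it exceeds a fixed $\tau>0$. By Lemma~\ref{lem:norm}, so does the index of $P=\Nm(Q_0(\tilde\varphi))$ at $\xi(x)$. We have $h^*(Q_0(\tilde\varphi))\leqslant h^*(Q_0)+O(e\abs a)$, and hence $h(P)=o(es)$. Also $\sum e_j=o(es)$ and $e_{j+1}/e_j\to\infty$. Theorem~\ref{thm:product} gives $j$ and a nonzero polynomial $U$ of bounded degree with
\[ U(\xi_j(x_j))=0,\qquad h(U)=o(s/a_j)=o(s_j).\]
After scaling one coefficient to $1$, the sequence $U$ defines a nonzero polynomial over $k_j$. But the coordinates of $\xi_j(x_j)$ are algebraically independent over $k_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vojta}]
Let $\kappa$ realize the index of $Q_0(\tilde\varphi)$ at $x$, and let $\gamma\neq0$ be the corresponding Taylor coefficient. All coefficients of smaller weight vanish. So multiplying $Q_0(\tilde\varphi)$ by a function regular at $x$ multiplies its $\kappa$-th coefficient by the value of that function at $x$.

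Given $v$, choose $\mu$ as in \eqref{eq:chart}. Then $\varphi^\mu=f\tilde\varphi$ for a function $f$ invertible at $x$. By \eqref{eq:relation}, the $\kappa$-th coefficients of $Q_0(\varphi^\mu)$ and $Q_1(\varphi^\mu)$ are $f(x)^e\gamma$ and $f(x)^e\gamma\,w(x)^{be}$. Bound both by means of $\norm\cdot_{v,x}$, apply \eqref{eq:chart}, and cancel $\abs{f(x)}_v^e$. This gives
\[\begin{split}
 \log\abs\gamma_v+be\log\max\{1,\abs{w(x)}_v\}\leqslant{}&\log\norm{(Q_0,Q_1)}_v+e\log\abs{\tilde\varphi(x)}_v\\
 &+c(v)e\abs a+\sum_j\abs{\kappa_j}\log R_j(v),
\end{split}\]
an inequality in which $\mu$ no longer appears. By Proposition~\ref{prop:index} we have $\abs{\kappa_j}=o(ea_j)$, so the last term has integral $o(es)$. Integrating and using the product formula for $\gamma$, we obtain
\[ be\,h(w)\leqslant e\,h(\varphi(x))+o(es).\]
Divide by $es$, and use \eqref{eq:hphi} and $b/s=(\epsilon+o(1))/s_1$.
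\end{proof}

\section{Finishing the proofs}\label{sec:finish}

We first return to the tower and the real homomorphism $\Phi=(\psi,\chi_1,\dotsc,\chi_r)$ of Section~\ref{sec:reduction}. A semiabelian variety need not split. We get around this by using the functions \eqref{eq:u} for high powers of the characters, for which the error in Lemma~\ref{lem:ell} is relatively small.

\begin{proof}[Proof of Proposition~\ref{prop:nondeg}]
Suppose that $\Phi$ annihilates the tower. Put $F_j=k_j(x_j)$ and $\alpha_j=\pi x_j$. Choose $w\in F_1\setminus k_1$, so that $h(w)/s_1$ has a positive limit. We may assume that $w$ is defined over the field that we embedded in $\bC$.

Fix a basis of characters of each torus $T_j$, and a section $\sigma$ of the polarization $L$ of $A_j$ that does not vanish at the image of $p$. For a basis character $\chi$, choose $a_\chi$ with $L\otimes P_\chi\cong t_{a_\chi}^*L$. Then $L\otimes P_{q\chi}\cong t_{qa_\chi}^*L$ for all integers $q$. Let $u_{q\chi}$ be the resulting function \eqref{eq:u}.

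Over $\bC$, give $L$ a metric with invariant curvature. The function $\ell^\bC_{q\chi}$ defines a flat metric on $P_{q\chi}$, and two metrics with the same curvature are proportional. Hence, on $G_j(\bC)$,
\begin{equation}\label{eq:logu}
 \log\abs{u_{q\chi}(g)}=q\ell^\bC_\chi(g)+\log\norm\sigma(\pi g+qa_\chi)-\log\norm\sigma(\pi g)+\text{const}.
\end{equation}
By Dirichlet's box principle, we can let $q\to\infty$ in such a way that all the points $qa_\chi$ tend to $0$. For large $q$ the $u_{q\chi}$ are then invertible near $p$, so they define nonzero elements of the $F_j$. Let $u_j$ be the tuple of these elements.

Choose $\psi_q\in\Hom(A,B)$ and integer vectors $\chi_{l,q}$ at bounded distance from $q\psi$ and $q\chi_l$. Put $f_l=u^{\chi_{l,q}}$, and let $\cM_q$ be the class attached to these data in Section~\ref{sec:relation}. We claim that there are constants $C,c>0$ such that, for all large $q$ as above,
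\begin{equation}\label{eq:three}
 \lim_ih_{\cM_q}\leqslant Cq,\qquad(\cM_q^{d-1}\cdot\cW)\leqslant Cq^{2d-2},\qquad(\cM_q^d)\geqslant cq^{2d}.
\end{equation}
Granting this, apply Proposition~\ref{prop:vojta} with $\epsilon=cq^2/(4dC)$, keeping $q$ fixed. It gives $Cq\geqslant\epsilon\lim h(w)/s_1$, which is false for large $q$.

For the first bound, $\psi_q\bar x^\ab=(\psi_q-q\psi)\bar x^\ab+o(1)$ has norm bounded independently of $q$. By Lemma~\ref{lem:ell}, the limit of $\norm{s_j^{-1}\log\abs{u_j}-q\,s_j^{-1}\ell(x_j)}_1$ is also bounded independently of $q$. So the $l$-th toric term of $h_{\cM_q}$ differs from $\frac12q^2\norm{\chi_l\bar x^\tor}_1=o(1)$ by $O(q)$.

For the second bound, compactify $G$ as a $(\bP^1)^{\dim T}$-bundle over $A$. Choose a projective model of $X$ that maps to this compactification and on which $w$ is a morphism, and an ample class $\cA$ on it. Each $u_{q\chi}$ is a quotient of two sections of $\pi^*L\otimes\cO(qD)$, where $D$ is a boundary divisor. So each $f_l$ is a quotient of two sections of a line bundle whose numerical class is $O(q^2)$. The class of $\psi_q^*L_B$ is $O(q^2)$ too. Hence $C'q^2\cA-\cM_q$ is pseudoeffective on a blow-up, with $C'$ independent of $q$. As $\cA$, $\cM_q$ and $\cW$ are nef there, the bound follows.

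For the third bound, choose $J$ such that the $\omega_{\chi_l}$ with $l\in J$ restrict to a basis of the span of all the $\omega_{\chi_l}$ on $T_pX$. Let $\omega_B$ be the invariant form representing $L_B$. Since $W_\Phi\cap T_pX=0$, the form
\begin{equation}\label{eq:form}
 (\pi^*\psi^*\omega_B)^{d-\abs J}\wedge\bigwedge_{l\in J}\sqrt{-1}\,\omega_{\chi_l}\wedge\overline{\omega_{\chi_l}}
\end{equation}
is positive on $X$ at $p$. By \eqref{eq:logu}, there are constants $c_{l,q}$ such that $q^{-2}(\log\abs{f_l}-c_{l,q})\to\ell^\bC_{\chi_l}$ in the $C^1$ topology, on a neighbourhood of $p$ independent of $q$. In particular $q^{-2}d\log f_l\to\omega_{\chi_l}$ there. Let $\vartheta\geqslant0$ be a smooth compactly supported function on $\bR$ with integral $1$, positive at the numbers $\ell^\bC_{\chi_l}(p)$. The smooth form
\[ \mu_l=\frac1{4\pi q^2}\,\vartheta\Bigl(\frac{\log\abs\zeta-c_{l,q}}{q^2}\Bigr)\sqrt{-1}\,\frac{d\zeta}\zeta\wedge\frac{d\bar\zeta}{\bar\zeta}\]
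has mass $1$ on $\bP^1$, so it represents $\cO(1)$. All the summands of $\cM_q$ are nef, and therefore
\[ (\cM_q^d)\geqslant\int_{X(\bC)}(\pi^*\psi_q^*\omega_B)^{d-\abs J}\wedge\bigwedge_{l\in J}f_l^*\mu_l.\]
The integrand is nonnegative. Divided by $q^{2d}$, it converges uniformly near $p$ to \eqref{eq:form} times a positive function. This proves \eqref{eq:three}.
\end{proof}

Theorem~\ref{thm:tower} is now proved. We shall mostly use it in the following form.

\begin{corollary}\label{cor:rank}
Let $(G_j,x_j,s_j)$ be a tower, with each $G_j$ contained in a fixed semiabelian variety $G_j'$. Let $H$ be a sequence of semiabelian varieties of constant dimension. Suppose that there are sequences of points $y\in H(\Kbar)$ and of homomorphisms $\phi_j\colon H\to G'_j$ with $\hh(x_j-\phi_j(y))=o(s_j)$ for all $j$. Then
\[ \sum_jd_j+\dim H>\sum_j\dim G_j.\]
\end{corollary}

\begin{proof}
The maps of abelian quotients and of the spaces $\Lambda$ induced by $G_j\subset G'_j$ have fixed rational left inverses $p_j^\ab$ and $p_j^\tor$. Put
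\[ \theta^\ab=\bigl(s_j^{-1/2}p_j^\ab\phi_j^\ab\bigr)_j,\qquad\theta^\tor=\bigl(s_j^{-1}p_j^\tor\phi_j^\tor\bigr)_j.\]
Then $\bar x^\ab=\theta^\ab(\pi y)+o(1)$ and $\bar x^\tor=\theta^\tor(\ell(y))+o(1)$, and $\rk\theta^\ab+\rk\theta^\tor\leqslant\dim H$. Take the orthogonal projectors whose kernels are the images of $\theta^\ab$ and $\theta^\tor$. They form bounded sequences in $\End(A)_\bR$ and $\End(\Lambda)$, and their limits are projectors of the same ranks. Since the normalized point is bounded, these limits define a real homomorphism which annihilates the tower. Its rank is at least $\sum\dim G_j-\dim H$. Apply Theorem~\ref{thm:tower}.
\end{proof}

From here on $G$ is again the fixed semiabelian variety of the introduction.

\begin{lemma}\label{lem:decompose}
Let $k=\bK_{O(\rho)}$ and $x\in G(\bK)$, and suppose that $N=N(x/k)$ is nonzero. There are fixed connected subgroups $0=N_0\subset\dotsb\subset N_m=N$ and a tower $(N_j/N_{j-1},x_j,s_j)$ with $\rho=o(s_m)$ such that
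\[ s_j\asymp\hh(x\bmod N_{j-1}),\qquad\hh\bigl((x\bmod N_{j-1})-x_j\bigr)=o(s_j),\qquad\sum_jd_j\leqslant\trdeg_kk(x).\]
\end{lemma}

\begin{proof}
Suppose that $N_{j-1}\subsetneq N$ has been constructed, and write $x^{(j-1)}=x\bmod N_{j-1}$. This point is not $k$-rational. So we can choose a scale $s_j\asymp\hh(x^{(j-1)})$, and $\rho=o(s_j)$. Define $N_j$ by $N_j/N_{j-1}=N(x^{(j-1)}/k_j)$. Then $N_{j-1}\subsetneq N_j\subset N$. Lift $x^{(j)}$ to a $k_j$-rational point of $G/N_{j-1}$, and let $x_j$ be the difference between $x^{(j-1)}$ and this lift. Then $x_j\in N_j/N_{j-1}$, and $N(x_j/k_j)=N_j/N_{j-1}$. If the process continues, then $s_{j+1}=o(s_j)$.

Finally $k(x^{(j)})\subset k_j$ and $k_j(x_j)=k_j(x^{(j-1)})$. Hence $d_j$ is at most the transcendence degree of $k(x^{(j-1)})$ over $k(x^{(j)})$, and we sum over $j$.
\end{proof}

\begin{theorem}[Ax--Schanuel inequality for heights]\label{thm:ax}
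Let $k=\bK_{O(\rho)}$, let $H$ be a sequence of algebraic subgroups of $G$, and let $x\in G(\bK)$ lie in $H+z$ with $z\in G(k)$. If $x\notin G(k)$, then
\[ \trdeg_kk(x)+\dim H\geqslant\dim N(x/k)+1.\]
\end{theorem}

\begin{proof}
Every component of $H$ contains a torsion point. After changing $z$ by torsion, we may therefore assume that $H$ is connected. Apply Corollary~\ref{cor:rank} to the tower of Lemma~\ref{lem:decompose}, with $y=x-z$ and with $\phi_j$ the projection $H\to G/N_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Enumerate the connected algebraic subgroups of $G$. If the theorem is false, then for each $i$ there is a counterexample $(X,\eta,H,z,x)$ with $C=i$ and with $\Sigma$ the first $i$ subgroups. Put $\rho=1+\eta+\hh(z)$, $k=\bK_{O(\rho)}$ and $N=N(x/k)$. For almost all $i$, we have $N\in\Sigma$ and $\hh(x\bmod N)\leqslant i\rho$. Hence $N\neq0$.

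We may discard linearly dependent equations of $X$ and scale one coefficient of each remaining equation to $1$. Then the sequence $X$ defines a closed set over $k$. The coset $x+N$ is also defined over $k$. So $X\cap(x+N)$ contains the Zariski closure of $x$ over $k$. This closure is irreducible and has positive dimension, and by Theorem~\ref{thm:ax} its dimension exceeds $\dim N-\dim H$. Specializing gives \eqref{eq:main} for almost all $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
If every element of $\Gamma$ is constant, then $\Gamma$ is finite and the assertion is clear. Otherwise let $P\colon\cC\to G^r$ be given by generators of $\Gamma$. Fix $t_1\in\cC(\Kbar)$, and let $G_0\neq0$ be the connected subgroup generated by $P(\cC)-P(t_1)$. Let $\delta$ be the image of an element of $\Gamma$ in a quotient $G/N'$, with $N'$ connected. There is a unique homomorphism $\phi_\delta\colon G_0\to G/N'$ such that
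\begin{equation}\label{eq:delta}
 \delta(t)=\phi_\delta\bigl(P(t)-P(t_1)\bigr)+\delta(t_1)\qquad(t\in\cC).
\end{equation}
For such homomorphisms put $\abs\phi=\abs{\phi^\ab}^2+\abs{\phi^\tor}$.

If $\phi_\delta^\ab=0$, then $\pi\delta$ is constant, hence torsion. If $\phi_\delta^\tor=0$, then $\delta$ is constant, hence torsion, modulo the abelian subvariety $\phi_\delta(G_0)$; so $\ell(\delta(t_1))=0$. Thus the additive maps $\delta\mapsto\pi\delta(t_1)\otimes1$ and $\delta\mapsto\ell(\delta(t_1))$ factor through $\phi_\delta^\ab$ and $\phi_\delta^\tor$ respectively. As $\Gamma$ is finitely generated, for fixed $N'$ we get
\begin{equation}\label{eq:constant}
 \hh(\delta(t_1))=O(\abs{\phi_\delta}).
\end{equation}

Suppose now that the theorem fails for sequences $t$ and $\gamma$ with $h(t)\to\infty$. Choose a scale $s_0\asymp h(t)$, and put $x_0=P(t)-P(t_1)$. The curve maps nonconstantly to every nonzero quotient of $G_0$, so $t$ is algebraic over the image of $x_0$ in such a quotient. Hence $(G_0,x_0,s_0)$ is a tower with one term, and $d_0=1$. By Theorem~\ref{thm:tower}, no real homomorphism of positive rank annihilates it. Normalizing $\phi^\ab$ and $\phi^\tor$ and passing to the limit, we deduce that $\hh(\phi(x_0))\asymp s_0\abs\phi$ for every sequence $\phi$ of homomorphisms from $G_0$ to a fixed group. With \eqref{eq:delta} and \eqref{eq:constant}, this shows that $\delta=\gamma\bmod N'$ satisfies
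\begin{equation}\label{eq:size}
 \hh(\delta(t))\asymp s_0\abs{\phi_\delta},\qquad\hh(\delta(t_1))=O\bigl(\hh(\delta(t))/s_0\bigr).
\end{equation}

Put $k=\bK_{O(s_0)}$, $x=\gamma(t)$ and $N=N(x/k)$. We claim that the Zariski closure of $x$ over $k$ is $x+N$. This is clear if $N=0$. Otherwise append $(G_0,x_0,s_0)$, as the last term, to the tower of Lemma~\ref{lem:decompose}. Apply Corollary~\ref{cor:rank} with $H=G_0$ and $y=x_0$, taking the identity for the last term and $\phi_j=\phi_{\gamma\bmod N_{j-1}}$ for the others. Its hypothesis holds by \eqref{eq:delta} and \eqref{eq:size}. We obtain
\[ \trdeg_kk(x)+1+\dim G_0>\dim N+\dim G_0,\]
which proves the claim. The fibre $V_t$ is defined over $k$ and contains $x$, so it contains $x+N$.

Finally let $\delta=\gamma\bmod N$. Since $\delta(t)$ is $k$-rational, \eqref{eq:size} shows that $\phi_\delta$ is bounded, so it takes finitely many values. It determines $\delta$ up to a constant, and the constants in the image of $\Gamma$ form a finite group. Therefore $\delta$ is fixed. The irreducible variety $\{(t',g):g\bmod N=\delta(t')\}$ is then defined over $\Kbar$, and its fibre over the generic point $t$ lies in $V$. So it is contained in $V$. It contains the graph of $\gamma$, which is a contradiction.
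\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multiples}]
Suppose that the first assertion fails. Then there is a sequence of isolated points $x$ with $1+\eta+\eta'/\abs n^\omega=o(\hh(x))$. Choose scales $s_2\asymp\hh(x)$ and $s_1\asymp\abs n^\omega s_2$, and put $k_j=\bK_{o(s_j)}$. Then $X$ is defined over $k_2$ and $Y$ over $k_1$. If $n$ is bounded, then $x$ is an isolated point of a closed set defined over $k_2$. It is then $k_2$-rational, which is absurd. So $\abs n\to\infty$.

Let $N=N(x/k_2)$, and write $x=x_2+z$ with $x_2\in N(\bK)$ and $z\in G(k_2)$. Put $x_1=[n]x_2$. On every subquotient of $G$, multiplication by $n$ multiplies $\hh$ by $\abs n^\omega$. Hence $[n]z$ is $k_1$-rational, and $(N,x_1,s_1)$, $(N,x_2,s_2)$ form a tower. Its loci satisfy $X_1+[n]z\subset Y$ and $X_2+z\subset X$.

Corollary~\ref{cor:rank}, with $H=N$ and $y=x_2$, gives $d_1+d_2>\dim N$. For almost all $i$, the subvarieties $X_2$ and $[n]^{-1}X_1$ of the smooth variety $N$ therefore meet in positive dimension at $x_2$. Translating by $z$ shows that $x$ is not isolated in $X\cap[n]^{-1}Y$, a contradiction.

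For the last assertion, let $Z^\circ$ be a nonempty open subset of a component, disjoint from the other components. Roots of unity are Zariski dense and have height zero. So there are $\dim Z^\circ$ linear forms of height zero that cut $Z^\circ$ in a nonempty finite set. Add them to the equations of $X$ and apply the first assertion.
\end{proof}

\begin{remark}\label{rem:ml}
Let $\Gamma\subset G(\Kbar)$ have finite rank $r$. Theorem~\ref{thm:main} recovers the known fact that $\hh$ is bounded on the points of $X\cap\Gamma$ that lie on no coset of positive dimension contained in $X$. If not, take $m\geqslant\max\{1,r\dim G\}$ such points $x_1,\dotsc,x_m$ whose heights are large and increase rapidly. The tuple lies in a subgroup $H\subset G^m$ of dimension at most $r\dim G$. Apply the theorem to $X^m$, and let $N_j\subset G$ be the kernel of the map between the projections of $N$ to $G^j$ and $G^{j-1}$. Each $N_j$ has positive dimension, for otherwise $\hh(x_j)$ would be bounded in terms of $x_1,\dotsc,x_{j-1}$. The left side of \eqref{eq:main} is then at most $\sum(\dim N_j-1)=\dim N-m$. This gives $m<\dim H$, a contradiction.
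\end{remark}

\appendix

\section{Homogeneity of intersection numbers}\label{app:homog}

Homogeneity in the weights is a standard ingredient of Vojta's method \cite{Fal91,Voj96}. We prove the version used in Section~\ref{sec:relation}, where the abelian and toric parts are scaled differently. By the Lefschetz principle we may work over $\bC$.

\begin{proposition}\label{prop:homog}
Let $X_j$ be irreducible varieties of dimensions $d_j\geqslant0$, with rational maps $(\alpha_j,u_j)$ to products of an abelian variety and a split torus. Let the $a_j$ be powers of $4$, and define $\cM$ and $\cM_a$ on $X=\prod X_j$ as in Section~\ref{sec:relation}. Then, with $d=\sum d_j$,
\[ (\cM_a^d)=(\cM^d)\prod_ja_j^{d_j}.\]
\end{proposition}

Put $T=\Gm^r$ and $G=B\times T$, and let $f$ be the endomorphism $[2]\times[4]$ of $G$. For irreducible subvarieties $Z,Y\subset G$ of complementary dimensions, let $\langle Z,Y\rangle$ be the number of points of $Z\cap(Y+g)$ for general $g\in G$. Extend this pairing to cycles by linearity.

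\begin{lemma}\label{lem:scaling}
We have $\langle f_*Z,Y\rangle=4^{\dim Z}\langle Z,Y\rangle$.
\end{lemma}

\begin{proof}
We first find a good compactification by the argument of Tevelev \cite{Tev07}. Let $Z^c$ be the closure of $Z$ in $B\times(\bP^1)^r$. The map $\tau\mapsto\tau^{-1}Z^c$ from $T$ to the Hilbert scheme is equivariant, so it extends to a morphism on some smooth projective toric variety $\overline T$. Let $\overline Z$ be the closure of $Z$ in $B\times\overline T$. The universal family over $\overline T$ has fibres of dimension $\dim Z$, and it contains
\[ \{(\tau,b,u)\in\overline T\times B\times T:(b,u\tau)\in\overline Z\}.\]
Over an orbit $O\subset\overline T$, this set is isomorphic to $(\overline Z\cap(B\times O))\times T$. Hence
\begin{equation}\label{eq:proper}
 \dim\bigl(\overline Z\cap(B\times O)\bigr)\leqslant\dim Z-(r-\dim O).
\end{equation}

The closure $\overline Y$ meets each boundary orbit $B\times O$ in dimension less than $\dim Y$. By \eqref{eq:proper} and Kleiman's transversality theorem, a general translate of $\overline Y$ misses $\overline Z$ on the boundary and meets it transversally in $G$. So $\langle Z,Y\rangle=[\overline Z]\cdot[\overline Y]$.

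The map $f$ extends to a finite endomorphism of $B\times\overline T$ which preserves every orbit. Hence $f(\overline Z)$ also satisfies \eqref{eq:proper}, and $\langle f_*Z,Y\rangle=[\overline Z]\cdot f^*[\overline Y]$. The rational cohomology of $B\times\overline T$ is generated by $H^1(B)$ and $H^2(\overline T)$, on which $f^*$ acts by $2$ and by $4$. So $f^*$ acts on $H^n$ by $2^n$. As $[\overline Y]$ has degree $2\dim Z$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:homog}]
The rational map $\Psi=(\psi\circ\alpha,(u^{\chi_l})_l)$ from $X$ to $G$ is a sum of rational maps $\Psi_j$ on the factors $X_j$. Replacing $\cM$ by $\cM_a$ composes $\Psi_j$ with the $(\log_4a_j)$-th iterate of $f$. If $d>\dim G$, both sides of the formula vanish.

Otherwise let $Y_0$ be the trace on $G$ of an intersection of $d$ general members of the system $L_B\boxtimes\cO(1,\dotsc,1)$ on $B\times(\bP^1)^r$. This intersection meets all boundary orbits properly. By Kleiman's theorem, $(\cM^d)$ is the degree of the rational map
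\[ X\times Y_0\dashrightarrow G,\qquad((x_j),y)\longmapsto\sum_j\Psi_j(x_j)-y,\]
the degree being zero on components where the map is not dominant. The same holds for $\cM_a$. For a given $j$, this degree equals $\langle\Psi_{j*}X_j,Y\rangle$, where $Y$ is the pushforward of $\prod_{j'\neq j}X_{j'}\times Y_0$ under $y-\sum_{j'\neq j}\Psi_{j'}(x_{j'})$. By Lemma~\ref{lem:scaling}, composing $\Psi_j$ with $f$ multiplies it by $4^{d_j}$. Repeating this for each factor gives the formula.
\end{proof}

\end{document}
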